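\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.8cm]{geometry}

\theoremstyle{plain}
\newtheorem{theor}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{propo}{Proposition}[section]
\newtheorem{corol}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{defin}{Definition}[section]
\newtheorem{notat}{Notation}[section]
\newtheorem{quest}{Question}[section]
\newtheorem{claim}{Claim}
\numberwithin{equation}{section}

\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\SL}{SL}
\newcommand{\N}{{\mathbb N}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\bS}{{\mathbb S}}
\newcommand{\bF}{{\mathbb F}}
\newcommand{\bG}{{\mathbb G}}
\newcommand{\cI}{{\mathcal I}}
\newcommand{\cJ}{{\mathcal J}}
\newcommand{\cZ}{{\mathcal Z}}
\newcommand{\cP}{{\mathcal P}}

\title[Isomorphisms of Quotient Groups]{Isomorphisms of Quotients of
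Permutation Groups of the Integers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction and Definitions}

The action of a permutation group can often be recovered from the abstract
group. The classical instance is the theorem of Schreier and Ulam \cite{SU}
that all automorphisms of the symmetric group of the integers are inner. A
quotient of a permutation group no longer acts on points, so recovery is harder.
Alperin, Covington and Macpherson \cite{ACM} nevertheless showed that each
automorphism of the symmetric group modulo the finitary permutations comes from
a bijection between cofinite sets; see also Truss \cite{Tr}. Shelah and
Stepr\={a}ns \cite{ShSt} considered the analogous group $\bG(\cI)$ for a Borel
ideal $\cI$, namely the permutations preserving $\cI$ modulo those with support
in $\cI$. They raised the problem of telling these groups apart up to
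isomorphism. That problem will be solved here for a class of ideals which
includes the sets of density zero and the ideal $\cI_{1/x}$ studied in
\cite{ShSt}. For these ideals every isomorphism of the groups is induced by a
bijection, and this is provable in ZFC.

A theorem of ZFC is not what the neighbouring results would predict. Two tools
are proposed in \cite{ShSt}: the least uncountable size of a maximal Abelian
subgroup, and the methods developed by Farah \cite{Fa} for the Boolean algebras
$\cP(\N)/\cI$. Under the Continuum Hypothesis the first has only one possible
value. Under the same hypothesis the quotient algebras of all summable ideals
are isomorphic \cite{JK} and have $2^{2^{\aleph_0}}$ automorphisms \cite{Ru}.
Rigidity theorems for such quotients normally rest on forcing axioms, as the
survey \cite{FGVV} explains. The closest recent work is that of De Bondt and
Thom \cite{DT} on metric reduced products of finite symmetric groups, which
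include the groups of \cite[Section~6]{ShSt}. There all isomorphisms are trivial
under the Open Colouring Axiom and Martin's Axiom, but not under the Continuum
Hypothesis. In the present argument no additional axiom is needed. The essential
ingredient is instead the locally testable codes of Dinur, Evra, Livne, Lubotzky
and Mozes \cite{DELLM}.

The precise statements use the following terminology.

\begin{notat}
The set $\{1,2,\ldots\}$ is denoted by $\N$. All ideals are proper ideals on
$\N$ containing the finite sets. Sets are identified with their characteristic
functions into the two element field $\Z_2$. Thus $A+B$ is the symmetric
difference, and $\cP(\N)$ is a compact group in which it makes sense to speak of
analytic sets. Given an ideal $\cI$, write $A\equiv_\cI B$ if $A+B\in\cI$. Let
$\bS(\cI)$ be the group of permutations $\pi$ of $\N$ such that $\pi$ and
$\pi^{-1}$ send members of $\cI$ to members of $\cI$. Let $\bF(\cI)$ consist of
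the permutations whose support $\supp(\pi)=\{n:\pi(n)\neq n\}$ is in $\cI$, and
let
$$\bG(\cI)=\bS(\cI)/\bF(\cI).$$
This group acts on $\cP(\N)/\cI$. Classes of sets and of permutations are
written $[A]$ and $[\pi]$.
\end{notat}

\begin{notat}
The ideal of sets of asymptotic density zero is denoted by $\cZ$. A {\em weight}
is a non-increasing function $h:\N\to(0,\infty)$ with divergent sum. It is
{\em doubling} if $\inf_n h(2n)/h(n)>0$. Write $h(A)=\sum_{n\in A}h(n)$ and let
$\cI_h=\{A:h(A)<\infty\}$.
\end{notat}

\begin{defin}
An ideal $\cI$ is a {\em growth ideal} if $B\in\cI$ whenever there are
$A\in\cI$ and $c\in\N$ such that
$$|B\cap[1,n]|\leq c\,|A\cap[1,cn]|+c\quad\text{for all } n.$$
It has the {\em Fubini property} if $\{n:\Pr(n\in N)\geq\epsilon\}\in\cI$
whenever $\epsilon>0$ and $N$ is a random subset of $\N$ all of whose values lie
in $\cI$.
\end{defin}

The second notion is a form of the property introduced by Kanovei and Reeken
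\cite{KR}.

\begin{defin}\label{d:sp}
An isomorphism $\Theta:\bG(\cI)\to\bG(\cJ)$ is {\em spatial} if there is an
injection $f:D\to\N$, with $\N\setminus D\in\cI$, such that:
\begin{enumerate}
\item a set $A\subseteq D$ is in $\cI$ if and only if $f(A)\in\cJ$;
\item if $\Theta[\pi]=[\pi']$ then $\pi'(f(n))=f(\pi(n))$ for all $n$ outside a
set in $\cI$, and $\supp(\pi')\setminus f(D)\in\cJ$.
\end{enumerate}
\end{defin}

If some member of $\bS(\cJ)$ has no fixed points then (2) implies that
$\N\setminus f(D)\in\cJ$, so $f$ is an isomorphism of the ideals in the usual
sense. This applies to all growth ideals and all the ideals $\cI_h$, because
they are preserved by the involution exchanging $2n-1$ and $2n$ for every $n$.

The main result is Theorem~\ref{t:main}: {\em If $\cI\subseteq\cZ$ is a growth
ideal with the Fubini property and $\cJ$ is any analytic ideal, then every
isomorphism from $\bG(\cI)$ onto $\bG(\cJ)$ is spatial.} It applies to $\cZ$, to
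the ideal of finite sets, and to $\cI_h$ whenever $h$ is doubling and
$\inf_n nh(n)>0$.

Section~2 shows that an isomorphism of the groups induces an isomorphism of
Boolean algebras. Section~3 arranges the codes of \cite{DELLM} into a tower.
Section~4, which contains the main idea, uses this tower to show that the graph
of the Boolean isomorphism is analytic. The theorem is proved in Section~5. It
is deduced there that all automorphisms of $\bG(\cZ)$ and $\bG(\cI_{1/x})$ are
inner, and that for $h$ as above the abstract group $\bG(\cI_h)$ determines $h$
up to a bounded factor. Section~6 shows that $1/x$ is the exact threshold: if
$\inf_n nh(n)=0$ then the Continuum Hypothesis provides $\bG(\cI_h)$ with
$2^{2^{\aleph_0}}$ automorphisms. Some remaining problems are listed in
Section~7.

\section{Recovering the Boolean algebra}

If $\psi$ is an injection from a subset of $\N$ into $\N$, then the set of
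points moved by $\psi$ is the union of three sets $A$ satisfying
$A\cap\psi(A)=\emptyset$. This holds because paths and cycles can be coloured
with three colours, and it will be called the {\em three set lemma}. If
$\pi\in\bS(\cJ)$ and $A\cap\pi(A)=\emptyset$, let $\pi_A$ be the involution equal
to $\pi$ on $A$, to $\pi^{-1}$ on $\pi(A)$ and to the identity elsewhere. It
belongs to $\bS(\cJ)$.

An element $a$ of a Boolean algebra {\em supports} an automorphism if the
automorphism fixes every element disjoint from $a$. By the three set lemma,
$[\supp(\pi)]$ is the least element of the completion of $\cP(\N)/\cJ$ which
supports the automorphism induced by $\pi$. In particular, $\bG(\cJ)$ acts
faithfully. A group of automorphisms has {\em many involutions} if every non-zero
element supports some member of the group of order two.

\begin{theor}\label{t:fr}
Let $G$ and $H$ be groups of automorphisms of complete Boolean algebras
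$\mathfrak A$ and $\mathfrak B$, both with many involutions. For each isomorphism
$\Theta:G\to H$ there is an isomorphism $\Phi:\mathfrak A\to\mathfrak B$ such
that $\Theta(g)=\Phi g\Phi^{-1}$ for all $g\in G$.
\end{theor}
\begin{proof}
This is \cite[384D]{Fr}.
\end{proof}

For an arbitrary ideal $\cJ$ the existence of many involutions has to be
established. The next two lemmas do this by adapting the classical way of
recognizing transpositions.

\begin{lemma}\label{l:five}
Let $\cI$ be a growth ideal. Every $E\notin\cI$ is the support of members of
$\bS(\cI)$ of orders $2$, $3$ and $5$. For every $\sigma\neq1$ in $\bG(\cI)$
there is $y\in\bG(\cI)$ such that $\sigma y\sigma^{-1}y^{-1}$ has order $5$.
\end{lemma}
\begin{proof}
Divide $E$ into blocks of $r$ consecutive elements and permute each block
cyclically. This changes $|A\cap[1,n]|$ by at most $r$ for all $A$ and $n$, so
the permutation is in $\bS(\cI)$. Given $\sigma\neq1$, choose $E\notin\cI$
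disjoint from its image under a representative of $\sigma$, and let $y$ have
order $5$ and support $E$. Then $\sigma y\sigma^{-1}$ and $y^{-1}$ have order $5$
and disjoint supports.
\end{proof}

\begin{lemma}\label{l:six}
Suppose that $\pi\in\bS(\cJ)$, that $A\cap\pi(A)=\emptyset$ and that $[A]$
supports no element of order two in $\bG(\cJ)$. Let $\tau=\pi_A$ and let
$\tau'=x\tau x^{-1}$, where $x\in\bS(\cJ)$. Then $[\tau\tau']^6=1$.
\end{lemma}
\begin{proof}
For each $w\in\bS(\cJ)$ the set $\{n\in A:w(n)\in A\setminus\{n\}\}$ is in $\cJ$.
Otherwise the three set lemma would yield $E\notin\cJ$ such that $w_E$ is defined
and has support contained in $A$. The same is true of $x(A)$. Let $N\in\cJ$ be
the union of these sets, for both $A$ and $x(A)$, as $w$ ranges over the words of
length at most three in $\tau$ and $\tau'$. Let $N'\in\cJ$ be the union of the
images of $N$ under those words.

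Consider the graph whose edges are the $2$-cycles of $\tau$ and of $\tau'$. If
the component of $n$ has at least four points, then $n$ lies on a path with four
distinct vertices. The first and last edges of this path belong to the same
involution. Each edge of $\tau$ meets $A$ and each edge of $\tau'$ meets $x(A)$,
so the path meets $N$ and $n\in N'$. Hence the component of any $n\notin N'$ has
at most three points, and $(\tau\tau')^6(n)=n$.
\end{proof}

For $M\subseteq\N$ the algebra $\cP(M)/\cJ$ is identified with the part of
$\cP(\N)/\cJ$ below $[M]$.

\begin{propo}\label{p:rec}
Let $\cI$ be a growth ideal, $\cJ$ an ideal and $\Theta:\bG(\cI)\to\bG(\cJ)$ an
isomorphism. There are $M\subseteq\N$ and an isomorphism
$\Phi:\cP(\N)/\cI\to\cP(M)/\cJ$ such that $[M]$ supports every element of
$\bG(\cJ)$ and
\begin{equation}\label{e:equi}
\Phi(ga)=\Theta(g)\Phi(a)\quad\text{for all } g\in\bG(\cI)\text{ and }
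a\in\cP(\N)/\cI .
\end{equation}
\end{propo}
\begin{proof}
Let $\mathfrak A$ be the completion of $\cP(\N)/\cI$. By Lemma~\ref{l:five},
$\bG(\cI)$ acts on it with many involutions. Let $\mathfrak B$ be the part of the
completion of $\cP(\N)/\cJ$ below the supremum of the supports of all elements of
$\bG(\cJ)$. Below any non-zero element of $\mathfrak B$ there is $[A]\neq0$ such
that $A\cap\pi(A)=\emptyset$ for some $\pi\in\bS(\cJ)$. If $[A]$ supported no
element of order two, then Lemma~\ref{l:six} would show that
$\sigma=\Theta^{-1}[\pi_A]$ contradicts Lemma~\ref{l:five}. So $\bG(\cJ)$ acts on
$\mathfrak B$ with many involutions, and Theorem~\ref{t:fr} provides
$\Phi:\mathfrak A\to\mathfrak B$. This map sends the support of $g$ to the
support of $\Theta(g)$.

Let $\rho\in\bS(\cI)$ have order $3$ and support $\N$, let $\Theta[\rho]=[\rho']$
and put $M=\supp(\rho')$. Then $[M]$ is the unit of $\mathfrak B$. If
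$A\cap\rho'(A)=\emptyset$ then, since $[\rho']^3=1$,
$$A\equiv_\cJ\supp(\rho'_A)\cap\supp((\rho'^{-1})_A).$$
By the three set lemma, the subalgebra of $\mathfrak B$ generated by the supports
is therefore $\cP(M)/\cJ$. In the same way the supports generate the subalgebra
$\cP(\N)/\cI$ of $\mathfrak A$. The restriction of $\Phi$ is as required.
\end{proof}

\section{A tower of codes}

The construction of \cite{DELLM} will be recalled first. Let $G$ be a finite
group. Let $A$ and $B$ be symmetric subsets of $G\setminus\{1\}$, each with a
fixed enumeration of length $r$, such that no element of $A$ is conjugate to an
element of $B$. A {\em square} is a set
$$[a,g,b]=\{(a,g,b),\ (a^{-1},ag,b),\ (a,gb,b^{-1}),\ (a^{-1},agb,b^{-1})\}$$
where $(a,g,b)\in A\times G\times B$. The four triples are distinct, so the set
$X$ of squares has $r^2|G|/4$ elements. Let $C_*$ be a subspace of $\Z_2^r$. A
function $x\in\Z_2^X$ {\em passes the test at} $g\in G$ if all rows and columns
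of the matrix $(x([a,g,b]))_{a\in A,b\in B}$ are in $C_*$. The functions passing
every test form a subspace $C(G,A,B,C_*)$. Call $(G,A,B)$ a
{\em $\lambda$-expander} if the normalized adjacency operators of the Cayley
graphs of $A$ and of $B$ have second largest eigenvalue at most $\lambda$.

\begin{theor}\label{t:ltc}
There are $\lambda\in(0,1)$ and $d\in\N$ with the following property. For each
sufficiently large multiple $r$ of $d$ there are a subspace $C_*$ of $\Z_2^r$ of
dimension at least $7r/8$ and a constant $c$ such that, for every
$\lambda$-expander $(G,A,B)$ as above, the space $C=C(G,A,B,C_*)$ satisfies:
\begin{enumerate}
\item $|t|\geq|X|/c$ for every non-zero $t\in C$;
\item if $x\in\Z_2^X$ fails the test at exactly $e$ elements of $G$ then
$|x+t|\leq ce$ for some $t\in C$.
\end{enumerate}
\end{theor}
\begin{proof}
See Sections~4 and~5 of the full version of \cite{DELLM}. The first proves the
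distance and the local testability for any sufficiently expanding triple, and the
second supplies the spaces $C_*$.
\end{proof}

Codes with the same parameters were found independently by Panteleev and Kalachev
\cite{PK}. What is needed here is a sequence of them in which each covers the
previous one. For a map $p:Y\to X$ of finite sets, define $p^*:\Z_2^X\to\Z_2^Y$
and $p_*:\Z_2^Y\to\Z_2^X$ by
$$p^*x=x\circ p\quad\text{and}\quad(p_*y)(a)=\sum_{p(b)=a}y(b).$$

\begin{propo}\label{p:tower}
Let $K=3^8$. There are a constant $L$ and, for $k\in\N$, non-empty finite sets
$X_k$, subspaces $C_k$ of $\Z_2^{X_k}$ and exactly $K$-to-one maps
$p:X_{k+1}\to X_k$ such that:
\begin{enumerate}
\item $\dim C_k\geq|X_k|/2$;
\item $|t|\geq|X_k|/L$ for every non-zero $t\in C_k$;
\item $C_k$ is the solution set of a system of linear equations, with at most $L$
variables in each equation and each variable in at most $L$ equations, such that
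if $x$ violates $e$ of the equations then $|x+t|\leq Le$ for some $t\in C_k$;
\item $p^*C_k\subseteq C_{k+1}$, $p_*C_{k+1}\subseteq C_k$ and $p_*p^*$ is the
identity.
\end{enumerate}
\end{propo}
\begin{proof}
Take $\lambda$ and $d$ from Theorem~\ref{t:ltc}. The group $\SL_3(\Z)$ has
Kazhdan's property (T); see \cite{Lu}. Hence the average of a finite symmetric
generating set containing the identity has norm uniformly less than $1$ in the
unitary representations without non-zero invariant vectors. Expanding a high
power of this average gives a list $s_1,\ldots,s_m$ in $\SL_3(\Z)$ whose average
has norm at most $\lambda$ in all such representations. By repeating the list it
may be arranged that $d$ divides $m$.

By Dirichlet's theorem there is a large prime $q\equiv1+4m\pmod{8m}$. The
subgroup $U$ of index $4m$ in $(\Z/q\Z)^\times$ has odd order, so its cosets can
be listed as $\pm U_1,\ldots,\pm U_{2m}$. By the usual estimate for Gauss sums, a
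non-trivial additive character has average of modulus at most $\sqrt q/|U|$ on
each coset. Take $q$ so large that this is at most $\lambda$ and that
Theorem~\ref{t:ltc} applies to $r=2m|U|$. In $\SL_3(\Z)\times\Z/q\Z$ define
$$A=\bigcup_{i=1}^m(\{s_i\}\times U_i)^{\pm1}\quad\text{and}\quad
B=\bigcup_{i=1}^m(\{s_i\}\times U_{m+i})^{\pm1},$$
and enumerate both sets. Let $G_k=\SL_3(\Z/3^k\Z)\times\Z/q\Z$. The elements of
$A$ and $B$ all have different, non-zero second coordinates. So $A$ and $B$ may
be regarded as subsets of $G_k\setminus\{1\}$ of size $r$, and no element of one
is conjugate to an element of the other.

To see that $(G_k,A,B)$ is a $\lambda$-expander, decompose $\ell^2(G_k)$
according to the characters of $\Z/q\Z$. On the summand of a non-trivial
character both adjacency operators have norm at most $\lambda$, by the choice of
$q$. The summand of the trivial character is $\ell^2(\SL_3(\Z/3^k\Z))$. Since
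reduction modulo $3^k$ is onto, its only $\SL_3(\Z)$-invariant vectors are the
constants. On their orthogonal complement the norms are at most $\lambda$, by the
choice of the $s_i$.

Let $X_k$ be the set of squares of $(G_k,A,B)$ and let $C_k=C(G_k,A,B,C_*)$. Each
test amounts to at most $r^2$ equations in $r^2$ variables, and each variable
occurs in four tests. Thus (2) and (3) follow from Theorem~\ref{t:ltc}. Each row
or column occurs in two tests, so there are $r|G_k|$ of them altogether. Each
imposes at most $r/8$ linear conditions, and (1) follows.

The reduction $G_{k+1}\to G_k$ has kernel of order $K$. It induces
$p:X_{k+1}\to X_k$, and the fibre over $[a,g,b]$ consists of the $K$ distinct
squares $[a,g',b]$ with $g'$ above $g$. The matrix of $p^*x$ at $g'$ is the
matrix of $x$ at $g$. The matrix of $p_*y$ at $g$ is the sum of the matrices of
$y$ at the elements above $g$. As $K$ is odd, this proves (4).
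\end{proof}

\section{The Boolean isomorphism has an analytic graph}

In this section $\cI\subseteq\cZ$ is a growth ideal, $\cJ$ is an analytic ideal,
and $\Theta$, $M$ and $\Phi$ are as in Proposition~\ref{p:rec}.

Although nothing is known about the definability of $\Phi$, it does preserve
Boolean equations with coefficients from the group. The plan is to describe every
element of $\cP(\N)/\cI$ by using only countably many such equations. Modulo
finite sets this can be done by copying each bit of a set along an infinite orbit
of a fixed permutation, where it remains legible in the quotient; compare
\cite{ACM,Tr}. Modulo $\cZ$ or $\cI_{1/x}$ copying fails, since a set in the
ideal can interrupt every orbit. Instead, the whole of the information up to a
given level will be stored in one member of $C_k$. The errors allowed by $\cI$
are eventually too few to change it.

\begin{notat}
Identify the sets $X_1,X_2,\ldots$ of Proposition~\ref{p:tower} with consecutive
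intervals partitioning $\N$, called {\em levels}. For $x\subseteq\N$ let
$x_k=x\cap X_k$. A sequence $(e_k)$ of non-negative integers is {\em small} if
there are $z\in\cI$ and $c$ such that $e_k\leq c|z_k|$ for all $k$.
\end{notat}

Sums of small sequences are small. Because $\cI\subseteq\cZ$, a small sequence
satisfies $e_k=o(|X_k|)$. Because the levels grow geometrically and $\cI$ is a
growth ideal, $x\in\cI$ if and only if $(|x_k|)$ is small. For the same reason, a
permutation which moves each point by at most one level belongs to $\bS(\cI)$.

\begin{defin}
A {\em sparse system} in the unknown sets $x^1,\ldots,x^s\subseteq\N$ is a family
of homogeneous linear equations over $\Z_2$ in the bits $x^i(n)$ such that, for
some constant $c$:
\begin{itemize}
\item each equation is assigned a level $k$, and involves between $1$ and $c$
bits $x^i(n)$, all with $n\in X_k\cup X_{k+1}$;
\item each bit occurs in at most $c$ equations.
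\end{itemize}
An {\em approximate solution} is a tuple of sets such that $(e_k)$ is small,
where $e_k$ is the number of equations of level $k$ which the tuple violates.
\end{defin}

\begin{defin}
For $\mathcal X\subseteq\cP(\N)$ let
$$\mathcal X^\Phi=\{B\subseteq M:[B]=\Phi[x]\text{ for some }x\in\mathcal X\}.$$
Call $\mathcal X$ {\em visible} if $\mathcal X^\Phi$ is analytic.
\end{defin}

Since $\Phi$ is additive, a translate of a visible set is visible.

\begin{lemma}\label{l:vis}
Whether a tuple is an approximate solution of a given sparse system depends only
on its class modulo $\cI$. The set of first coordinates of the approximate
solutions is visible.
\end{lemma}
\begin{proof}
There are $O(|X_k|)$ equations of level $k$. So the system splits into finitely
many parts, in each of which the equations of level $k$ can be indexed by
distinct points of $X_k$. A tuple is an approximate solution if and only if, for
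each part, the set $V$ of indices of violated equations is in $\cI$.

Fix a part and an unknown $x^i$. The relation ``$x^i(n)$ occurs in the equation
with index $e$'' is a bipartite graph of bounded degree. It is therefore a
disjoint union of finitely many partial injections $e\mapsto n$, each moving
points by at most one level. By the three set lemma it may be assumed that each
of them is either a restriction of the identity or has disjoint domain and range.
Each then extends to some $\pi\in\bS(\cI)$ with $\pi^2=1$. It follows that
$$V=\sum_{j=1}^l\left(E_j\cap\pi_j(x^{i_j})\right)$$
for certain fixed $E_j\subseteq\N$, $\pi_j\in\bS(\cI)$ and $i_j\leq s$. This
proves the first assertion.

Choose $E'_j$ and $\pi'_j$ with $[E'_j]=\Phi[E_j]$ and $[\pi'_j]=\Theta[\pi_j]$.
By \eqref{e:equi}, sets $y^1,\ldots,y^s\subseteq M$ represent the image of an
approximate solution exactly when
$$\sum_{j=1}^l\left(E'_j\cap\pi'_j(y^{i_j})\right)\in\cJ$$
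for each part. The left side is a continuous function of the $y^i$ and $\cJ$ is
analytic. So these tuples form an analytic set, as does its projection.
\end{proof}

Choose $1=k_0<k_1<\cdots$ such that
\begin{equation}\label{e:rest}
|X_{k_{i+1}}|\geq|X_{k_i}|\,4^{|X_{k_i}|}.
\end{equation}
For $\nu\in\{0,1\}$ let $R_\nu$ be the union of the intervals $[k_i,k_{i+1})$
with $i\equiv\nu\pmod2$.

\begin{defin}
Let $T_\nu$ be the set of all $t\subseteq\N$ such that:
\begin{itemize}
\item $t_k\in C_k$ and $p_*t_{k+1}=t_k$ for all $k$;
\item $t_{k+1}=p^*t_k$ for all but finitely many $k\in R_\nu$.
\end{itemize}
\end{defin}

Thus each level of $t$ determines all earlier ones, while new information is
added only outside $R_\nu$, with finitely many exceptions. The set $T_\nu$ is a
Borel subgroup of $\cP(\N)$. If $t\in T_\nu$ is non-zero then $t_k\neq0$, and
hence $|t_k|\geq|X_k|/L$, for all large $k$. Consequently
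\begin{equation}\label{e:inj}
\text{distinct members of $T_\nu$ are distinct modulo $\cI$.}
\end{equation}
Let $\Sigma_\nu$ be the sparse system in one unknown $x$ whose equations of level
$k$ are the following: those of Proposition~\ref{p:tower}(3) for $x_k$, the
coordinates of $p_*x_{k+1}=x_k$ and, when $k\in R_\nu$, the coordinates of
$x_{k+1}=p^*x_k$.

\begin{lemma}\label{l:exact}
A set $x$ is an approximate solution of $\Sigma_\nu$ if and only if
$x\equiv_\cI t$ for some $t\in T_\nu$.
\end{lemma}
\begin{proof}
A member of $T_\nu$ violates only finitely many equations, so one direction
follows from Lemma~\ref{l:vis}. Conversely, let $x$ be an approximate solution
and let $t_k\in C_k$ be nearest to $x_k$. By Proposition~\ref{p:tower}(3) the
sequence $(|x_k+t_k|)$ is small. So $t=\bigcup_kt_k$ satisfies $t\equiv_\cI x$
and is itself an approximate solution. Now $p_*t_{k+1}+t_k$ belongs to $C_k$ and
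has size $o(|X_k|)$. By Proposition~\ref{p:tower}(2) it is zero for all large
$k$. In the same way $t_{k+1}+p^*t_k\in C_{k+1}$ is zero for all large
$k\in R_\nu$. Redefining finitely many $t_k$ as $p_*t_{k+1}$, working downwards,
gives a member of $T_\nu$.
\end{proof}

The next lemma is the linearity test of Blum, Luby and Rubinfeld \cite{BLR}, with
the proof from \cite{BCHKS}.

\begin{lemma}\label{l:blr}
Let $S$ be finite or countable and let $F:\Z_2^S\to\Z_2$ be Haar measurable.
Suppose that $F(\xi)+F(\eta)\neq F(\xi+\eta)$ with probability at most
$\epsilon<1/2$, for independent uniform $\xi$ and $\eta$. Then there is a finite
$S'\subseteq S$ such that $F(\xi)=\sum_{i\in S'}\xi(i)$ with probability at least
$1-\epsilon$.
\end{lemma}
\begin{proof}
The Fourier coefficients $a_\chi$ of $(-1)^F$ are real and
$\sum_\chi a_\chi^2=1$. Hence
$1-2\epsilon\leq\sum_\chi a_\chi^3\leq\max_\chi a_\chi$. Finally,
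$a_\chi=1-2\Pr((-1)^F\neq\chi)$.
\end{proof}

It can now be shown that a single level of $t$, although it is a finite set, can
be read in the quotient. The long intervals in $R_\nu$ leave room to write down
the value of every linear functional on an earlier level. The use of such a
table, and of expanders to keep repeated entries consistent, is borrowed from the
theory of probabilistically checkable proofs \cite{ALMSS,PY}.

\begin{lemma}\label{l:read}
For every $j$ and $\nu$ the set $\{t\in T_\nu:t_j=0\}$ is visible.
\end{lemma}
\begin{proof}
Recall that there are constants $\Delta$ and $\gamma>0$ such that every finite
set carries a graph of degree at most $\Delta$ in which at least $\gamma|S|$
edges leave each set $S$ containing at most half the vertices \cite{Lu}. Such a
graph will be called an expander.

The system $\Sigma_\nu$ will be enlarged by equations involving four new unknowns
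$u^1,\ldots,u^4$. Consider any $i\equiv\nu\pmod 2$ with $k_i\geq j$, and write
$k=k_i$ and $n=k_{i+1}$. Let $\varphi:X_n\to X_k$ be the iterate of $p$, and let
$$W=\{w\in C_k:p_*^{\,k-j}w=0\}.$$
Let $W^*$ be the dual space and, for $a\in X_k$, let $\delta_a\in W^*$ be
evaluation at $a$. The fibres of $\varphi$ have equal size, which by
\eqref{e:rest} is at least $|W^*|^2$. So there are $Y\subseteq X_n$ with
$|Y|\geq|X_n|/2$ and $\xi_y,\eta_y\in W^*$, for $y\in Y$, such that
$(\varphi(y),\xi_y,\eta_y)$ takes every value in $X_k\times W^*\times W^*$
equally often. For $y\in Y$ give the bits $u^1(y),u^2(y),u^3(y),u^4(y)$ the
respective labels
$$\xi_y,\qquad\eta_y,\qquad\xi_y+\eta_y,\qquad\xi_y+\delta_{\varphi(y)}.$$
For each $\zeta\in W^*$ put an expander on the set of all bits labelled $\zeta$.
At level $n$ add the equations saying that adjacent bits are equal, and also
\begin{equation}\label{e:had}
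u^1(y)+u^2(y)=u^3(y)\quad\text{and}\quad u^1(y)+u^4(y)=x(y)\qquad(y\in Y).
\end{equation}
Doing this for all such $i$ yields a sparse system. By Lemma~\ref{l:vis} it
suffices to show that the first coordinates of its approximate solutions are,
modulo $\cI$, exactly the $t\in T_\nu$ with $t_j=0$.

If $t\in T_\nu$ and $t_j=0$, then for all large $i$ as above $t_k\in W$ and
$t_n=t_k\circ\varphi$. Give each bit labelled $\zeta$ the value $\zeta(t_k)$.
With $x=t$, only finitely many equations are violated.

Conversely, let $(x,u^1,\ldots,u^4)$ be an approximate solution. By
Lemmas~\ref{l:vis} and~\ref{l:exact} it may be assumed that $x=t\in T_\nu$. Let
$i\equiv\nu\pmod2$ tend to infinity. Then eventually $t_n=t_k\circ\varphi$, and
$o(|Y|)$ equations of level $n$ are violated. Let $F(\zeta)$ be a majority value
of the bits labelled $\zeta$. By expansion, only $o(|Y|)$ labelled bits differ
from the majority value for their label. Therefore \eqref{e:had} implies that,
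for a uniformly chosen $(a,\xi,\eta)\in X_k\times W^*\times W^*$,
$$F(\xi)+F(\eta)=F(\xi+\eta)\quad\text{and}\quad
F(\xi)+F(\xi+\delta_a)=t_k(a)$$
with probability $1-o(1)$. By the first equality and Lemma~\ref{l:blr} there is
$w\in W^{**}=W$ such that $F(\zeta)=\zeta(w)$ for all but a fraction $o(1)$ of
the $\zeta\in W^*$. Both $\xi$ and $\xi+\delta_a$ are uniform, so the second
equality gives $|t_k+w|=o(|X_k|)$. As $t_k+w\in C_k$, it follows that $t_k=w$
once $i$ is large. Hence $t_j=p_*^{\,k-j}w=0$.
\end{proof}

\begin{lemma}\label{l:store}
There are sets $P^0,P^1\subseteq\N$ and $\sigma_1,\sigma_2,\sigma_3\in\bS(\cI)$
such that the six sets $\sigma_l(P^\nu)$ have union $\N\setminus X_1$ and every
subset of $P^\nu$ has the form $t\cap P^\nu$ with $t\in T_\nu$.
\end{lemma}
\begin{proof}
The kernel of $p_*$ on $C_{k+1}$ has dimension at least
$(1/2-1/K)|X_{k+1}|\geq|X_{k+1}|/3$. So there is $P_{k+1}\subseteq X_{k+1}$ with
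$|P_{k+1}|\geq|X_{k+1}|/3$ such that restriction maps this kernel onto
$\Z_2^{P_{k+1}}$. Let $P^\nu=\bigcup_{k\notin R_\nu}P_{k+1}$. Choose permutations
$\sigma_l$ preserving each level such that the three sets $\sigma_l(P_{k+1})$
cover $X_{k+1}$ for every $k$.

Given $z\subseteq P^\nu$, define $t$ by induction, starting with $t_1=0$. If
$k\in R_\nu$ let $t_{k+1}=p^*t_k$. Otherwise let $t_{k+1}=p^*t_k+v$, where $v$ is
chosen in the kernel so that $t_{k+1}$ agrees with $z$ on $P_{k+1}$. By
Proposition~\ref{p:tower}(4), $t\in T_\nu$.
\end{proof}

\begin{theor}\label{t:an}
The set $\Gamma=\{(A,B)\in\cP(\N)\times\cP(M):\Phi[A]=[B]\}$ is analytic.
\end{theor}
\begin{proof}
For $c\in C_j$ let $T_\nu(j,c)=\{t\in T_\nu:t_j=c\}$. This Borel set is empty or
a translate of $T_\nu(j,0)$, so it is visible by Lemma~\ref{l:read}. Let
$\Gamma_\nu=\Gamma\cap(T_\nu\times\cP(M))$. Then
$$\Gamma_\nu=\bigcap_{j\in\N}\ \bigcup_{c\in C_j}
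T_\nu(j,c)\times T_\nu(j,c)^\Phi .$$
Indeed, the inclusion from left to right is clear. If $(t,B)$ belongs to the
right side, then for each $j$ there is $t'\in T_\nu$ with $\Phi[t']=[B]$ and
$t'_j=t_j$. By \eqref{e:inj} the set $t'$ does not depend on $j$, so $t'=t$. Thus
$\Gamma_\nu$ is analytic.

Choose $Q^\nu$ and $\sigma'_l$ with $[Q^\nu]=\Phi[P^\nu]$ and
$[\sigma'_l]=\Theta[\sigma_l]$. By Lemma~\ref{l:store} and \eqref{e:equi}, a pair
$(A,B)$ is in $\Gamma$ if and only if there are six pairs
$(t^{l,\nu},B^{l,\nu})\in\Gamma_\nu$ such that
$$A\setminus X_1=\bigcup_{l,\nu}\sigma_l(t^{l,\nu}\cap P^\nu)
\quad\text{and}\quad
B\equiv_\cJ\bigcup_{l,\nu}\sigma'_l(B^{l,\nu}\cap Q^\nu).$$
This condition is analytic.
\end{proof}

\begin{corol}\label{c:count}
If $\cI\subseteq\cZ$ is an analytic growth ideal then $\bG(\cI)$ has at most
$2^{\aleph_0}$ automorphisms.
\end{corol}
\begin{proof}
By \eqref{e:equi} an automorphism is determined by the analytic set $\Gamma$.
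\end{proof}

\section{Isomorphisms are spatial}

The passage from a measurable lifting to a map on points is due to Farah
\cite{Fa} for non-pathological analytic P-ideals, and to Kanovei and Reeken
\cite{KR} under the Fubini property. Claims~\ref{c:1} and~\ref{c:2} below are a
version of their result, proved here for completeness.

\begin{theor}\label{t:main}
Let $\cI\subseteq\cZ$ be a growth ideal with the Fubini property and let $\cJ$ be
an analytic ideal. Every isomorphism $\Theta:\bG(\cI)\to\bG(\cJ)$ is spatial.
\end{theor}
\begin{proof}
Take $M$ and $\Phi$ from Proposition~\ref{p:rec}. By Theorem~\ref{t:an} and the
Jankov--von Neumann uniformization theorem \cite[18.1]{Ke}, there are universally
measurable maps $F:\cP(M)\to\cP(\N)$ and $F':\cP(\N)\to\cP(M)$ such that
$[F(B)]=\Phi^{-1}[B]$ and $[F'(A)]=\Phi[A]$ for all $A$ and $B$. In the following
claims $B$ and $B'$ denote independent, uniformly random subsets of $M$.

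\begin{claim}\label{c:1}
There are $D_0\equiv_\cI\N$ and finite sets $S_n\subseteq M$, for $n\in D_0$, such
that the map
$$H(E)=\{n\in D_0:|E\cap S_n|\text{ is odd}\}$$
satisfies $[H(E)]=\Phi^{-1}[E]$ for every $E\subseteq M$.
\end{claim}
\begin{proof}
The random set $F(B)+F(B')+F(B+B')$ always lies in $\cI$. Let $D_0$ consist of
those $n$ which belong to it with probability less than $1/10$. By the Fubini
property, $D_0\equiv_\cI\N$. For $n\in D_0$, Lemma~\ref{l:blr} provides $S_n$ such
that $\Pr(n\in F(B)+H(B))\leq1/10$.

Fix $E\subseteq M$. The map $H$ is additive and $E+B$ is uniformly distributed.
So each $n\in D_0\cap(F(E)+H(E))$ belongs to $F(E)+F(B)+F(E+B)$ with probability
at least $8/10$. This random set always lies in $\cI$, and therefore
$F(E)+H(E)\in\cI$.
\end{proof}

\begin{claim}\label{c:2}
There are $D_1\equiv_\cI\N$ and $f:D_1\to M$ such that
$[f^{-1}(E)]=\Phi^{-1}[E]$ for every $E\subseteq M$.
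\end{claim}
\begin{proof}
The set of $n\in D_0$ with $S_n=\emptyset$ is in $\cI$, because
$H(M)\equiv_\cI\N$. The random set $H(B\cap B')+(H(B)\cap H(B'))$ always lies in
$\cI$, and its value at $n\in D_0$ is
$$\sum_{i,j\in S_n,\ i\neq j}B(i)B'(j).$$
If $|S_n|\geq2$ this is a non-zero bilinear form, so it equals $1$ with
probability at least $1/4$. By the Fubini property,
$D_1=\{n\in D_0:|S_n|=1\}\equiv_\cI\N$. Let $f(n)$ be the element of $S_n$.
\end{proof}

\begin{claim}\label{c:3}
The map $f$ is one-to-one on some $D\subseteq D_1$ with $D\equiv_\cI\N$.
\end{claim}
\begin{proof}
For a uniformly random $A\subseteq\N$, the set $N=A+f^{-1}(F'(A))$ always lies in
$\cI$. So $D=\{n\in D_1:\Pr(n\in N)<1/4\}\equiv_\cI\N$. Suppose that $n\neq n'$
and $f(n)=f(n')$. With probability $1/2$ exactly one of $n$ and $n'$ is in $A$,
and then one of them is in $N$. Hence they are not both in $D$.
\end{proof}

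Restrict $f$ to $D$. Then $\Phi[A]=[f(A)]$ for all $A\subseteq D$. This gives
condition (1) of Definition~\ref{d:sp}, and also $f(D)\equiv_\cJ M$. Let
$\Theta[\pi]=[\pi']$. Since $[M]$ supports $[\pi']$, the set
$\supp(\pi')\setminus f(D)$ is in $\cJ$. The partial injection
$\psi=\pi^{-1}f^{-1}\pi'f$ is therefore defined outside a set in $\cI$. By
\eqref{e:equi}, $\psi(A)\equiv_\cI A$ for each subset $A$ of its domain. The three
set lemma shows that the points moved by $\psi$ form a set in $\cI$, which proves
condition (2).
\end{proof}

The next lemma verifies the hypotheses for the ideals mentioned in the
introduction.

\begin{lemma}\label{l:ex}
The ideal $\cZ$ is a Borel growth ideal with the Fubini property. So is $\cI_h$
for every doubling weight $h$. If $h$ is any weight with $\inf_nnh(n)>0$ then
$\cI_h\subseteq\cZ$.
\end{lemma}
\begin{proof}
These ideals are clearly Borel, and $\cZ$ is clearly a growth ideal. Let $h$ be
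doubling and $A\in\cI_h$, and let $B$ be an infinite set with
$|B\cap[1,n]|\leq c|A\cap[1,cn]|+c$ for all $n$. Let $(a_i)$ and $(b_j)$ be the
increasing enumerations. If $i\geq1$ and $ci<j\leq c(i+1)$ then $a_i\leq cb_j$, so
$h(b_j)\leq c'h(a_i)$ for a constant $c'$. Hence $B\in\cI_h$.

Let $N$ be a random set and $E=\{n:\Pr(n\in N)\geq\epsilon\}$. If $N$ takes its
values in $\cZ$, then $\epsilon|E\cap[1,n]|/n$ is at most the expectation of
$|N\cap[1,n]|/n$, which tends to $0$ by bounded convergence. If $N$ takes its
values in $\cI_h$, choose $c$ with $\Pr(h(N)\leq c)\geq1-\epsilon/2$. Integrating
$h(N)$ over this event gives $\epsilon h(E)/2\leq c$.

The last assertion follows from the inequality
$|A\cap(m,n]|/n\leq h(A\setminus[1,m])/(nh(n))$.
\end{proof}

For constant $h$, Theorem~\ref{t:main} includes the description of the
automorphisms given in \cite{ACM}. The outer automorphisms found there turn out
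to be peculiar to the ideal of finite sets.

\begin{corol}\label{c:inner}
Let $\cI\subseteq\cZ$ be an analytic growth ideal which has the Fubini property
and contains an infinite set. Then $\bG(\cI)$ has trivial centre and all its
automorphisms are inner. In particular, this holds for $\cZ$ and for
$\cI_{1/x^\alpha}$ with $0<\alpha\leq1$.
\end{corol}
\begin{proof}
The centre is trivial by Lemma~\ref{l:five}. Let $f:D\to\N$ witness that a given
automorphism is spatial. The complements of $D$ and $f(D)$ are in $\cI$. Since
$\cI$ is a growth ideal with an infinite member, every sufficiently sparse
infinite subset of $D$ is in $\cI$. After one such set is removed from $D$, both
complements are infinite. Then $f$ extends to a member of $\bS(\cI)$, and the
automorphism is conjugation by it.
\end{proof}

\begin{lemma}\label{l:dist}
Let $h$ and $g$ be weights and let $f:D\to\N$ be an injection such that, for
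$A\subseteq D$, $A\in\cI_h$ if and only if $f(A)\in\cI_g$. Then there is $c$ such
that $h(n)/c\leq g(f(n))\leq ch(n)$ for all $n\in D$ outside a set in $\cI_h$.
\end{lemma}
\begin{proof}
Suppose that none of the sets $E_i=\{n\in D:g(f(n))>2^ih(n)\}$ is in $\cI_h$.
Then $g(f(E_i))=\infty$, so there are pairwise disjoint finite $A_i\subseteq E_i$
with $1\leq g(f(A_i))\leq1+g(1)$. Their union is in $\cI_h$ but its image is not
in $\cI_g$. This contradiction gives one inequality, and the other follows by
considering $f^{-1}$.
\end{proof}

\begin{corol}\label{c:class}
Let $h$ be a doubling weight with $\inf_nnh(n)>0$ and let $g$ be any weight. Then
$\bG(\cI_h)$ and $\bG(\cI_g)$ are isomorphic if and only if both $g/h$ and $h/g$
are bounded. In particular, the groups $\bG(\cI_{1/x^\alpha})$, for
$0\leq\alpha\leq1$, are pairwise non-isomorphic.
\end{corol}
\begin{proof}
If both ratios are bounded then the ideals are equal. Conversely, suppose that
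the groups are isomorphic. By Theorem~\ref{t:main} and Lemma~\ref{l:dist} there
are $c$ and an injection $f:D\to\N$ such that $\N\setminus D\in\cI_h$,
$\N\setminus f(D)\in\cI_g$ and $h(m)/c\leq g(f(m))\leq ch(m)$ for all $m\in D$.
As $D$ has density one, for each large $n$ there is $m\in D\cap[1,2n]$ with
$f(m)\geq n$. Hence $g(n)\geq h(2n)/c$, and $h/g$ is bounded.

It follows that $\inf_nng(n)>0$, so $f(D)$ also has density one. The same
argument applied to $f^{-1}$ gives $g(2n+1)\leq g(2n)\leq ch(n)$ for large $n$.
Since $h$ is doubling, $g/h$ is bounded.
\end{proof}

\section{It is possible that $\bG(\cI_h)$ has many automorphisms}

The ideal of sets $A$ with $\sum_{n\in A}1/(n\log(n+1))<\infty$ satisfies all the
hypotheses of Theorem~\ref{t:main} except that it is not contained in $\cZ$. The
following theorem shows that this hypothesis cannot be omitted. Its proof adapts
the usual construction of automorphisms of a saturated reduced product, with a
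language that grows so as to keep track of the weight.

\begin{theor}\label{t:ch}
Assume that $2^{\aleph_0}=\aleph_1$. If $h$ is a weight with $\inf_nnh(n)=0$ then
$\bG(\cI_h)$ has $2^{2^{\aleph_0}}$ automorphisms. In particular, not all of them
are spatial.
\end{theor}
\begin{proof}
For a finite $B\subseteq\N$ and $i\in\N$, let $\mathfrak M_i(B)$ be the structure
whose universe is the disjoint union of $\Sym(B)$ and $\cP(B)$. It has relations
for multiplication, for the action of permutations on sets and for the support of
a permutation. It also has $2^i+1$ unary predicates recording, for $A\subseteq B$,
the value of
$$c_i(A)=\lfloor2^i\min(1,h(A))\rfloor .$$
Write $\bar a\sim_q\bar b$ if two tuples satisfy the same formulas of quantifier
rank at most $q$. The language is finite and relational, so each class of $\sim_q$
is defined by a single formula of rank at most $q$. Moreover, the number of
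$\sim_i$-classes of $(i+1)$-tuples has a bound $\tau_i$ which does not depend on
$B$.

Choose $n_1<n_2<\cdots$ such that $n_ih(n_i)\leq8^{-i}$ and such that
$B_i=(n_i,n_{i+1}]$ contains $\tau_i+1$ disjoint sets of weight at least
$2h(1)+1$. In each of these sets, pair off points whose weights lie in the same
interval $(2^{-l-1}h(1),2^{-l}h(1)]$. The points left over have total weight at
most $2h(1)$. This yields $\tau_i+1$ {\em special} involutions of $B_i$. Their
supports are disjoint and have weight at least $1$, and they change the weight of
each point by a factor of at most $2$. Put $\mathfrak M_i=\mathfrak M_i(B_i)$.
Regard members of $\prod_i\cP(B_i)$ as subsets of $\N$, and members of
$\prod_i\Sym(B_i)$ as permutations of $\N$.

\begin{claim}\label{c:4}
Every element of $\bG(\cI_h)$ has a representative in $\prod_i\Sym(B_i)$.
\end{claim}
\begin{proof}
The set $N_i=\{m\leq n_i:h(m)\leq4^ih(n_i)\}$ has weight at most $2^{-i}$, so
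$N=[1,n_1]\cup\bigcup_iN_i$ is in $\cI_h$. Let $\pi\in\bS(\cI_h)$. By
Lemma~\ref{l:dist} there is $c$ such that, for all $m$ outside a set in $\cI_h$,
neither $m$ nor $\pi(m)$ is in $N$ and their weights differ by a factor of at most
$c$. For such an $m$, if one of $m$ and $\pi(m)$ is at most $n_i$ and the other is
not, then $4^i<c$. This happens for only finitely many $m$. So, outside a set in
$\cI_h$, the permutation $\pi$ keeps each point in its own interval $B_i$. Extend
the resulting partial injection of each $B_i$ to a permutation of $B_i$.
\end{proof}

Let $\Pi$ be the disjoint union of $\prod_i\Sym(B_i)$ and $\prod_i\cP(B_i)$. Call
a non-empty $\rho\subseteq\Pi^2$ {\em good} if, for any
$(a_1,b_1),\ldots,(a_l,b_l)\in\rho$ and any $q$,
$$(a_1(i),\ldots,a_l(i))\sim_q(b_1(i),\ldots,b_l(i))\quad\text{in }\mathfrak M_i$$
for all but finitely many $i$. The relation $\{(1,1)\}$ is good, and so are
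inverses and increasing unions of good relations.

\begin{claim}\label{c:5}
Let $\rho$ be countable and good.
\begin{enumerate}
\item For each $a\in\Pi$ there is $b\in\Pi$ such that $\rho\cup\{(a,b)\}$ is good.
\item There are $a\in\Pi$ and $b^0,b^1\in\Pi\cap\bS(\cI_h)$ such that
$[b^0]\neq[b^1]$ and both $\rho\cup\{(a,b^0)\}$ and $\rho\cup\{(a,b^1)\}$ are good.
\end{enumerate}
\end{claim}
\begin{proof}
Write $\rho=\{(a_l,b_l):l\in\N\}$. Choose $q_i\to\infty$ so slowly that
$(a_l(i))_{l\leq q_i}\sim_{q_i+1}(b_l(i))_{l\leq q_i}$ for all large $i$. For such
$i$ there is $b(i)$ with
$$(a_1(i),\ldots,a_{q_i}(i),a(i))\sim_{q_i}(b_1(i),\ldots,b_{q_i}(i),b(i)),$$
and (1) follows. For (2), the choice of $\tau_i$ provides distinct special
involutions $b^0(i)$ and $b^1(i)$ such that
$$(b_1(i),\ldots,b_i(i),b^0(i))\sim_i(b_1(i),\ldots,b_i(i),b^1(i)).$$
Then $b^0$ and $b^1$ are in $\bS(\cI_h)$ and differ on a set of infinite weight.
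Applying (1) to $\rho^{-1}$ gives $a$ such that $\rho\cup\{(a,b^0)\}$ is good. By
the last display, $\rho\cup\{(a,b^1)\}$ is good as well.
\end{proof}

Enumerate $\Pi$ in order type $\omega_1$. Build a binary tree of height $\omega_1$
consisting of countable good relations, increasing along branches. At limits take
unions. At step $\alpha$ first use (1) to put element number $\alpha$ into both
the domain and the range, and then use (2) to obtain the two successors.

The union along a branch induces a bijection of $\Pi$ modulo finite changes. This
bijection respects multiplication, the action and supports. It also preserves
membership in $\cI_h$, because $A\in\cI_h$ if and only if
$\sum_i2^{-i}c_i(A\cap B_i)<\infty$. Hence it preserves membership in
$\bS(\cI_h)$ and in $\bF(\cI_h)$, and by Claim~\ref{c:4} it induces an
automorphism of $\bG(\cI_h)$. By (2), the $2^{\aleph_1}$ branches give distinct
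automorphisms. Only $2^{\aleph_0}$ automorphisms can be spatial.
\end{proof}

Combining this with Corollary~\ref{c:inner} settles the case of doubling weights
tending to zero. If $\inf_nnh(n)>0$ then all automorphisms of $\bG(\cI_h)$ are
inner, provably in ZFC. If $\inf_nnh(n)=0$ then the Continuum Hypothesis implies
that there are outer automorphisms.

\section{Questions}

The Fubini property played no part in Theorem~\ref{t:an} or
Corollary~\ref{c:count}.

\begin{quest}
Does Theorem~\ref{t:main} hold for all growth ideals contained in $\cZ$?
\end{quest}

Sections~5 and~6 do not decide the automorphism problem for a weight which is
bounded below by $1/x$ but is not doubling.

\begin{quest}
For which such weights are all automorphisms of $\bG(\cI_h)$ inner?
\end{quest}

\begin{quest}
Does the Continuum Hypothesis imply that there are non-isomorphic summable ideals
whose groups are isomorphic?
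\end{quest}

Quotients of full symmetric groups have been compared up to elementary
equivalence by Shelah and Truss \cite{ST}. The argument of Section~4 uses
infinitely many parameters and does not answer the corresponding question here.

\begin{quest}
Does the first order theory of $\bG(\cI_{1/x^\alpha})$ determine $\alpha$?
\end{quest}

\end{document}
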